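\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}

\def\R{{\mathbb R}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\A{{\mathcal A}}
\def\M{{\mathcal M}}
\DeclareMathOperator{\ac}{ac}
\newcommand{\tv}[1]{[\![#1]\!]}
\def\Pf{\noindent{\em Proof}. }
\def\Rem{\noindent{\em Remark}. }
\def\done{\hfill$\square$\medskip}

\begin{document}

\title{Uniform Solutions and the Decision Problem\\ for Functions of One Real Variable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The first-order theory of the real numbers is decidable. We ask what happens when the numbers are replaced by functions, so that solutions must vary continuously with a parameter. Darni\`ere and Tressl showed that the ring of continuous semialgebraic functions of two or more variables defines the integers. The case of one variable remained open. We prove that the ring of continuous semialgebraic functions on the line, or on any semialgebraic curve, has a decidable theory. This holds over every real closed field, and for the continuous functions definable in any o-minimal expansion of such a field.

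We also prove that the ring of all real analytic functions on the line is decidable, even with a symbol for the variable, and so is the ring of Nash functions. In particular, Hilbert's tenth problem has a positive solution for these rings.

Our rings resemble those in the Kripke models that Beeson used for independence proofs in constructive geometry, whose elements are functions with Puiseux expansions. We examine the exceptional points omitted from those models, and determine exactly when solutions near the individual points can be assembled into one function. This translates every first-order statement into a decidable monadic theory of the ordered line.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The aims of this paper}
Tarski's decision method \cite{tarski} answers every first-order question about the addition and multiplication of real numbers. Often, however, the data of a problem depend on a parameter, and we want a {\em uniform} solution, one that follows the data continuously. The unknowns are then functions, and the question is about a ring of functions.

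The ring closest to Tarski's setting is that of the continuous semialgebraic functions on a semialgebraic set $X$.\footnote{A set is semialgebraic if it is a Boolean combination of sets defined by polynomial inequalities, and a function is semialgebraic if its graph is. A Nash function is one that is both semialgebraic and analytic.} If $X$ is connected and of pure dimension at least two, this ring defines $\Z$, by a theorem of Darni\`ere and Tressl \cite{dt}, and so it is undecidable. Their work left open the case of curves, including the line itself. Our first aim is to settle that case: the ring is decidable.

Our second aim concerns analytic functions. The ring of entire functions is undecidable \cite{robinson}, while the ring of germs of analytic functions at a single point is decidable \cite{kochen}. Between these lie the functions analytic along the whole real line. We show that they too form a decidable ring.

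Our third aim is to explain both results by one theorem, which reduces any first-order property of a tuple of functions to the behavior of the functions near each point and the order in which those behaviors occur.

\subsection{Why might a uniform solution fail to exist?}\label{section:why}
A similar question arises in Beeson's independence proofs for constructive geometry \cite[\S10]{beeson}. He builds Kripke models whose root is a ring of functions of one real variable $t$. Puiseux expansions show that each of these functions has only finitely many exceptional points. The leaves of the model are ordinary fields, obtained by evaluating at points that are not exceptional. A statement can be true at every leaf and still fail at the root, because no single function serves as a witness. Beeson uses this to show that particular statements are unprovable. We want a test that applies to every statement.

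For that we must know all the reasons why a witness can fail to exist. Consider first the equation
$$ t\,y=|t|. $$
It has a solution for each value of $t$, but no continuous solution near $t=0$. The trouble is at an exceptional point, and it can be seen in the leading terms of the expansions on the two sides of that point.

Now consider
$$ y^3-3y=t. $$
Near each value of $t$ there is an analytic solution, since the cubic always has a simple real root. But a continuous solution on the whole line would take every real value, and that would make $y^3-3y$ one-to-one. Here no single point is to blame. A solution must start on the lowest branch and end on the highest, and it has no way to change branches.

We will show that these are the only two kinds of obstruction. The first belongs to the theory of valued fields. The second is a combinatorial question about labeling the points of a line with finitely many labels. Both can be decided.

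\subsection{The main results}
\begin{itemize}
\item The rings of continuous semialgebraic functions, of Nash functions, and of real analytic functions on $\R$ are decidable, with a symbol for the identity function $t$ (Theorem~\ref{theorem:line}).
\item If $X$ is a set of dimension at most one, definable in an o-minimal expansion of a real closed field, then the ring of continuous definable functions on $X$ is decidable (Theorem~\ref{theorem:curves}). The o-minimal structure itself need not be decidable.
\item Enlarging the real closed field, or passing to an o-minimal expansion, gives an elementary extension of the ring of continuous semialgebraic functions on the line (Theorem~\ref{theorem:transfer}).
\item Each of the three rings on $\R$ becomes undecidable if we add a predicate for the constants, and none of them can be decided in elementary time (Theorem~\ref{theorem:limits}).
\end{itemize}

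\subsection{Past work on rings of functions}
The use of continuous functions as the real numbers of an intuitionistic model goes back to Scott \cite{scott}. The ring of {\em all} continuous functions on $\R$ is undecidable, by work of Cherlin \cite{cherlin}. If one keeps semialgebraicity and drops continuity, the ring is decidable; see Astier \cite{astier}.

For continuous semialgebraic functions on curves, several parts of the structure were already understood. The lattice of zero sets is decidable by monadic methods; see Tressl \cite{tressl}. One-sided germs form a real closed valuation ring, and these rings were treated by Cherlin and Dickmann \cite{cd}. The closest work to ours is that of Palomino Piepenborn \cite{palomino}. He proved the decidability of the rings of germs at a point of a curve, and studied the global functions as a lattice-ordered module, where one may multiply by fixed functions but may not multiply two unknowns. We claim no novelty for the decidability of the germs. Section~\ref{section:local} derives the particular form of elimination that we need from a theorem of Pas.

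Decision problems for complex analytic functions are reviewed by Pheidas and Vidaux in the introduction to \cite{pv}. We know of no earlier decision method for real analytic or Nash functions on the line.

The form of Theorem~\ref{theorem:elimination}, which reduces a formula to a statement about truth sets, is due to Feferman and Vaught \cite{fv}. It was extended to sheaves over Boolean spaces by Comer \cite{comer}, and a related passage from local to global underlies van den Dries's elimination theory for the algebraic integers \cite{vddintegers}. Over a Boolean space, local witnesses can always be patched together. Our second example shows that over a line they cannot. The new ingredient here is Lemma~\ref{lemma:gluing}, which takes the place of patching.

\section{Numbers that are functions}

\subsection{Three rings}
We treat three cases together. In each, $R$ is a real closed field and $\A$ is a ring of functions from $R$ to $R$.
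\begin{description}
\item[(C)] An o-minimal expansion of $R$ is given, and $\A$ consists of the continuous functions definable in it, with parameters.\footnote{An expansion is o-minimal if every definable subset of $R$ is a finite union of points and intervals; see \cite{vdd}. The reader may think throughout of semialgebraic functions on $\R$.}
\item[(N)] $R=\R$, and $\A$ consists of the Nash functions.
\item[(O)] $R=\R$, and $\A$ consists of all the real analytic functions.
\end{description}
Our algorithms depend on which of the three cases we are in. In case (C) they depend neither on $R$ nor on the expansion.

The letters $x$ and $f$ usually stand for tuples $x_1,\ldots,x_n$ and $f_1,\ldots,f_n$. A {\em $\Q$-semialgebraic} set is one given by a formula of ordered fields without parameters. By Tarski's theorem we can always take that formula to be quantifier-free.

\begin{Definition}
A {\bf pointwise condition} on $f\in\A^n$ is a condition ``$f(a)\in S$ for all $a\in R$'', where $S\subseteq R^n$ is $\Q$-semialgebraic. A {\bf global formula} is built from pointwise conditions by Boolean connectives and quantifiers over $\A$.
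\end{Definition}

Polynomial equations are pointwise conditions, so every formula of ring theory is a global formula.

\subsection{Tame sets and their monadic theory}

\begin{Definition}
A set $E\subseteq R$ is {\bf sparse} if it is finite, in cases (C) and (N), or if it is closed and discrete, in case (O). The {\bf gaps} of $E$ are the maximal open intervals disjoint from $E$. A set is {\bf tame} if it is a union of points and gaps of some sparse set.
\end{Definition}

The tame sets form a Boolean algebra. For $g\in\A$ the set where $g>0$ is tame, by o-minimality or by the identity theorem. Hence $f^{-1}(S)$ is tame whenever $f\in\A^n$ and $S$ is semialgebraic.

Let $\M$ be the structure with two sorts, points of $R$ and tame sets, and with the relations $<$ and $\in$. It has no addition or multiplication. We call its formulas {\em monadic}. Sparseness is expressible by a monadic formula, since a tame set is sparse exactly when it contains no interval.

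Two tuples of tame sets, possibly over different fields, have the {\em same finite pattern} if there are finite sets $E$ and $E'$ of equal size such that each set in the first tuple is a union of points and gaps of $E$, and its counterpart is the union of the corresponding points and gaps of $E'$. The correspondence is the one that preserves order. For this purpose we regard points as singletons.

We use the following theorem of Rabin \cite[\S2]{rabin}: {\em the theory of the ordered real unit interval, with quantifiers over points and over $F_\sigma$ sets, is decidable.}

\begin{Lemma}\label{lemma:monadic}
In each of the three cases:

(i) Tuples with the same finite pattern satisfy the same monadic formulas.

(ii) Given a monadic formula $\Psi$ and $\Q$-semialgebraic sets $X_1,\ldots,X_k\subseteq R$, we can decide whether $\M\models\Psi(X_1,\ldots,X_k)$.
\end{Lemma}

\Pf Ad (i): In case (O), an order automorphism of $\R$ carries one tuple to the other. In the other cases we argue back and forth. Suppose a new tame set is added to the first tuple. Add its finitely many boundary points to $E$, and add equally many points to the corresponding gaps of $E'$. This is possible because the order is dense and has no endpoints. We obtain a counterpart for the new set, and the enlarged tuples again have the same finite pattern. The claim follows by induction on formulas.

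Ad (ii): We first show that $\M$ has a decidable theory. Identify $\R$ with $(0,1)$ as an ordered set. Tame sets are $F_\sigma$. In case (O), a set $X$ is tame if and only if every point has an adjoining open interval on each side that is contained in $X$ or disjoint from $X$. In case (N) we require the same at the two ends of the line. These conditions can be stated in Rabin's language, so his theorem applies. By (i), the theory in case (C) is the same as in case (N).

Now each $X_i$ is a finite union of points and intervals with algebraic endpoints, so we can compute the pattern of $X_1,\ldots,X_k$. By (i) it suffices to decide the monadic sentence saying that some tuple with this pattern satisfies $\Psi$. \done

\section{What happens near one point?}\label{section:local}
For $a\in R$, let $\A_a$ be the ring of germs at $a$ of continuous definable, Nash, or analytic functions, according to the case. A germ need only be defined near $a$.

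\begin{Definition}
A {\bf local formula} is a first-order formula in the language of rings with three more unary predicates $P^-$, $P^0$, and $P^+$. In $\A_a$ these say that a germ is positive just to the left of $a$, at $a$, and just to the right of $a$. For a local formula $\varphi(x)$ and $f\in\A^n$, the {\bf truth set} is
$$ \tv{\varphi(f)}=\{a\in R:\ \A_a\models\varphi(f)\}. $$
\end{Definition}

\subsection{Leading terms}
Let $F$ be a field with a valuation $v$, where $v(0)=\infty$. An {\em angular component} is a multiplicative map $\ac$ from $F$ to the residue field that vanishes only at $0$ and agrees with the residue map on the units of the valuation ring. For a Puiseux series with leading term $cs^q$, one should think of $v$ as $q$ and of $\ac$ as $c$. The language has three sorts, for the field, the residue field, and the value group with $\infty$.

\begin{Theorem}[Pas {\cite[Theorem 4.1]{pas}}]\label{theorem:pas}
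In the theory of henselian valued fields of residue characteristic zero with an angular component, quantifiers over the field can be eliminated. Thus a formula with free field variables $x$ and free residue variables $\alpha$ is equivalent to a Boolean combination of formulas
$$ \theta(\ac p_1(x),\ldots,\ac p_k(x),\alpha)\qquad\mbox{and}\qquad \eta(v(p_1(x)),\ldots,v(p_k(x))), $$
where $p_i\in\Z[x]$, $\theta$ is a formula about the residue field, and $\eta$ is a formula about the value group.
\end{Theorem}

The theory is recursively axiomatized, so the equivalent formula can be found by searching for a proof.

For $g\in\A_a$, put $g_-(s)=g(a-s)$ and $g_+(s)=g(a+s)$. We now specify a valued field $F$, with valuation ring $V$, that contains these germs.

In cases (N) and (O), let $V$ be the ring of Nash or analytic germs at $s=0$, and $F$ its fraction field. Let $v$ be the order of vanishing and $\ac$ the leading coefficient. The implicit function theorem shows that $V$ is henselian. The residue field is $\R$, the value group is $\Z$, and $g\mapsto g_+$ is an isomorphism of $\A_a$ with $V$.

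In case (C), let $F$ be the field of germs of definable functions on intervals $(0,\varepsilon)$. This field is real closed. The germs bounded by an element of $R$ form a convex, hence henselian, valuation ring $V$. The residue field is $R$, the residue of a germ being its limit at $0$. The value group is divisible and nontrivial. By the monotonicity theorem, $g\mapsto(g_-,g_+)$ is an isomorphism
\begin{equation}\label{eq:stalk}
\A_a\ \cong\ \{(u,w)\in V\times V:\ \mbox{$u$ and $w$ have the same residue}\}.
\end{equation}
To define $\ac$, note that the positive elements of $F$ form a $\Q$-vector space under multiplication. Choose a complement $G$ to the subspace of positive units of $V$, with $s\in G$. Each nonzero $u\in F$ is uniquely an element of $G$ times a unit, and we let $\ac u$ be the residue of that unit. Then $u$ and $\ac u$ have the same sign, and $\ac(s^q)=1$ for rational $q$.

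In all cases the residue field and the value group have decidable theories. We will also use the fact that, for rational $q_i$, the truth of a formula $\eta(q_1\gamma,\ldots,q_k\gamma)$ is the same for every positive element $\gamma$ of every divisible ordered abelian group. This follows from quantifier elimination for those groups.

\subsection{Local formulas depend only on leading terms}

\begin{Lemma}\label{lemma:leading}
Given a local formula $\varphi(x)$, we can compute a finite set $\Pi\subseteq\Z[x]$ and a Boolean combination of conditions
$$ \theta\big((\ac p(x_-))_{p\in\Pi},\,(\ac p(x_+))_{p\in\Pi}\big),\qquad
\eta\big((v(p(x_-)))_{p\in\Pi}\big),\qquad \eta\big((v(p(x_+)))_{p\in\Pi}\big) $$
that is equivalent to $\varphi$ in every $\A_a$. Here the $\theta$ are formulas about the ordered field $R$, and the $\eta$ are formulas about the value group.
\end{Lemma}

\Pf In cases (N) and (O), $\A_a\cong V$ is definable in the valued field, and so are the three predicates. Indeed, $P^+(g)$ says $\ac g_+>0$, and $P^0(g)$ says in addition that $v(g_+)=0$. The predicate $P^-(g)$ says that $v(g_+)$ is even and $\ac g_+>0$, or $v(g_+)$ is odd and $\ac g_+<0$. The order of the residue field is defined by its squares. So Theorem~\ref{theorem:pas} applies directly.

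In case (C) we use induction on $\varphi$. The equation $g=0$ says $\ac g_-=\ac g_+=0$. The predicates $P^\pm(g)$ say $\ac g_\pm>0$, and $P^0$ is as before. This handles atomic formulas, and Boolean connectives are immediate.

Consider $\exists y\,\varphi(x,y)$. After passing to disjunctive normal form, we may assume that $\varphi$ is a conjunction $\theta\land\eta_-\land\eta_+$ of conditions of the three kinds. By (\ref{eq:stalk}), choosing $y$ amounts to choosing $y_-$ and $y_+$ in $V$ with a common residue $c$. Hence $\exists y\,\varphi$ is equivalent to
$$ \exists c,\alpha_-,\alpha_+\ \big(\theta(\alpha_-,\alpha_+)\land\chi_-(x_-,c,\alpha_-)\land\chi_+(x_+,c,\alpha_+)\big). $$
Here the quantifiers range over $R$, and $\chi_\pm(z,c,\alpha)$ says that there is a $w\in V$ with residue $c$ such that the angular components of the $p(z,w)$ are $\alpha$ and their values satisfy $\eta_\pm$.

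Each $\chi_\pm$ is a formula about one valued field, so we can rewrite it by Theorem~\ref{theorem:pas}. The variables $c,\alpha_-,\alpha_+$ do not occur in the resulting value-group formulas. Passing once more to disjunctive normal form, we can therefore absorb their quantifiers into the residue-field formulas. \done

\begin{Lemma}\label{lemma:ordinary}
Let $\varphi(x)$ and $\Pi$ be as in Lemma~\ref{lemma:leading}.

(i) We can compute a $\Q$-semialgebraic set $S_\varphi\subseteq R^n$ with the following property. If $f\in\A_a^n$ and each $p(f)$, for $p\in\Pi$, has constant sign on a neighborhood of $a$, then $\A_a\models\varphi(f)$ if and only if $f(a)\in S_\varphi$.

(ii) For $f\in\A^n$, the set $\tv{\varphi(f)}$ is tame.

(iii) If $n=1$, then $\tv{\varphi(t)}$ is $\Q$-semialgebraic, and we can compute it.
\end{Lemma}

\Rem Zero counts as a sign. Part (i) says that away from exceptional points only the value $f(a)$ matters, as at the leaves of Beeson's models.
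\medskip

\Pf Ad (i): Each $p(f)$ is either the zero germ or a unit. So $\ac p(f_\pm)=p(f(a))$, and $v(p(f_\pm))$ is $\infty$ or $0$ according as $p(f(a))$ is zero or not. Substitute this into Lemma~\ref{lemma:leading} and decide the value-group sentences that arise. What remains is a formula of ordered fields in $f(a)$.

Ad (ii): Outside a sparse set the hypothesis of (i) holds. So $\tv{\varphi(f)}$ differs from the tame set $f^{-1}(S_\varphi)$ by a sparse set.

Ad (iii): If a nonzero polynomial $p$ vanishes to order exactly $k\ge0$ at $a$, then
$$ v(p(a\pm s))=k\,v(s),\qquad \ac p(a\pm s)=(\pm1)^k\,p^{(k)}(a)/k!\,. $$
Partition $R$ into finitely many $\Q$-semialgebraic sets according to these orders. On each of them the value-group conditions have fixed truth values, which we can compute, and the residue-field conditions are formulas of ordered fields in $a$. \done

\section{Assembling germs into a function}
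Throughout this section we fix a finite set $\Delta$ of local formulas $\varphi(x,y)$, where $y$ is a single variable. Given $f\in\A^n$, we want to describe all possible tuples of truth sets $\tv{\varphi(f,g)}$, for $\varphi\in\Delta$, as $g$ ranges over $\A$.

\subsection{Cells and labels}
Choose a finite set $\Pi\subseteq\Z[x,y]$ that is closed under $\partial/\partial y$ and contains, for each $\varphi\in\Delta$, the polynomials given by Lemma~\ref{lemma:leading} and those occurring in a quantifier-free description of $S_\varphi$.

We apply cylindrical decomposition \cite[Theorem 2.3.1]{bcr}. It gives a finite partition of $R^n$ into semialgebraic sets $B$, and on each $B$ continuous semialgebraic functions $\xi_1<\cdots<\xi_l$ (possibly none), with two properties.
\begin{itemize}
\item For $x\in B$, the $\xi_j(x)$ are exactly the roots in $R$ of those polynomials $p(x,Y)$, with $p\in\Pi$, that are not identically zero in $Y$.
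\item Every $p\in\Pi$ has constant sign on the {\em graph} of each $\xi_j$, and on each of the {\em bands} into which these graphs divide $B\times R$.
\end{itemize}
We call the graphs and bands {\em cells}, and $B$ their {\em base}. Applying the theorem over the real algebraic numbers, we see that the data can be taken $\Q$-semialgebraic. By Tarski's theorem they can be computed, and they work over every $R$. Each cell is contained in or disjoint from each $S_\varphi$.

On each graph there is a $p\in\Pi$ with
\begin{equation}\label{eq:simple}
p=0\quad\mbox{and}\quad \partial p/\partial y\neq0 .
\end{equation}
To see this, take one point of the graph and differentiate a suitable member of $\Pi$ until the root becomes simple. The signs are then the same on the whole graph. On a band (\ref{eq:simple}) is impossible, since a polynomial in $Y$ that vanishes on an interval is zero.

\begin{Definition}
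A {\bf label} is a quadruple $\lambda=(D^-,D^0,D^+,\Delta')$, consisting of three cells and a subset $\Delta'$ of $\Delta$. A tuple of germs $(f,g)$ at $a$ {\bf has label $\lambda$} if its values lie in $D^-$ just to the left of $a$, in $D^0$ at $a$, and in $D^+$ just to the right of $a$, and the formulas of $\Delta$ that it satisfies are those in $\Delta'$. The {\bf steady label} of a cell $D$ is
$$ \lambda_D=(D,D,D,\{\varphi\in\Delta: D\subseteq S_\varphi\}). $$
\end{Definition}

There are finitely many labels, and every tuple of germs has exactly one. Having label $\lambda$ is expressed by a local formula $\lambda(x,y)$, since cells are described by sign conditions. By Lemma~\ref{lemma:ordinary}(i), a tuple that stays in one cell $D$ on a neighborhood of $a$ has label $\lambda_D$ at $a$.

\subsection{Plans}

\begin{Definition}\label{definition:plan}
A {\bf plan} for $f\in\A^n$ assigns a label $\ell(a)$ to each $a\in R$, subject to two conditions.

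(a) There are a sparse set $E$ and, for each gap $J$ of $E$, a cell $D_J$, such that $\ell=\lambda_{D_J}$ on $J$. For $a\in E$, the cells $D^-$ and $D^+$ of $\ell(a)$ are the cells of the gaps immediately to the left and right of $a$.

(b) For every $a\in R$, if $\lambda=\ell(a)$, then $\A_a\models\exists y\,\lambda(f,y)$.
\end{Definition}

Condition (a) does not mention $f$, and condition (b) concerns one point at a time. The germs that witness (b) at different points are not required to agree with each other.

In the analytic cases we need two approximation theorems. Let $w_0$ and $\varepsilon$ be continuous functions on $\R$, with $\varepsilon>0$. {\em There is a real analytic function $w$ with $|w-w_0|<\varepsilon$ everywhere} (Carleman \cite{carleman}). {\em If $w_0$ and $\varepsilon$ are semialgebraic, then $w$ can be taken to be a Nash function} (Efroymson \cite{efroymson}; see also \cite[\S8.8]{bcr}).

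\subsection{Every plan can be carried out}

\begin{Lemma}[Gluing]\label{lemma:gluing}
An assignment of labels $\ell$ is a plan for $f$ if and only if there is a $g\in\A$ such that $(f,g)$ has label $\ell(a)$ at every point $a$.
\end{Lemma}

\Rem Analytic germs cannot be pasted together with cutoff functions. We will see that an analytic plan either stays on graphs, in which case the germs already fit, or runs through bands, in which case there is room to approximate.
\medskip

\Pf Suppose $g$ is given. The sets $(f,g)^{-1}(D)$ are tame, so there is a sparse set $E$ on each gap of which $(f,g)$ stays in one cell. This gives (a), and the germs of $g$ witness (b).

Conversely, let $\ell$ be a plan, with $E$ and $D_J$ as in (a). For each $a\in E$, use (b) to choose a germ $g_a$ such that $(f,g_a)$ has label $\ell(a)$. Condition (b) also shows that $f$ maps each gap $J$ into the base of $D_J$.
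\smallskip

{\em Step 1: a continuous solution.} We construct a continuous function $h$ on $R$ such that
\begin{equation}\label{eq:h}
\mbox{$h=g_a$ near each $a\in E$,\quad and\quad $(f,h)$ maps each gap $J$ into $D_J$.}
\end{equation}
Put $h(a)=g_a(a)$ for $a\in E$. If $D_J$ is the graph of $\xi$, put $h=\xi\circ f$ on $J$. By (a), this agrees with $g_a$ on the part of $J$ near an endpoint $a$.

If $D_J$ is a band, choose a continuous semialgebraic function $\sigma$ on its base whose graph lies in the band. We can take the average of the two bounding functions, or the only bounding function plus or minus $1$, or $0$ if there is none. Let $J=(a,b)$. By (a) there are $a<a'<b'<b$ such that $(f,g_a)$ is continuous with values in $D_J$ on $(a,a']$, and likewise $(f,g_b)$ on $[b',b)$. Take continuous piecewise linear functions $\mu_a,\mu_b$ with values in $[0,1]$, such that $\mu_a$ is $1$ near $a$ and $0$ from $a'$ on, while $\mu_b$ is $0$ up to $b'$ and $1$ near $b$. On $J$ put
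$$ h=\mu_a\,g_a+\mu_b\,g_b+(1-\mu_a-\mu_b)\,(\sigma\circ f). $$
If an end of $J$ is infinite, we take the corresponding weight to be zero. The vertical sections of a band are intervals, so (\ref{eq:h}) holds.

In case (C), $E$ is finite, so $h$ is definable. By (\ref{eq:h}), $(f,h)$ has the prescribed labels on $E$ and the steady labels on the gaps, and we take $g=h$. From now on we are in case (N) or (O). In case (N), $h$ is semialgebraic.
\smallskip

{\em Step 2: some $D_J$ is a graph.} Let $p$ satisfy (\ref{eq:simple}) on $D_J$, and let $a\in E$ be an endpoint of $J$. On one side of $a$ we have $p(f,g_a)=0$ and $(\partial p/\partial y)(f,g_a)\neq0$. These germs are analytic, so the same holds just on the other side of $a$. Hence (\ref{eq:simple}) holds on the cell of the neighboring gap, and that cell is a graph too.

Only finitely many points of $E$ lie between any two gaps, so every $D_J$ is a graph. By (\ref{eq:simple}) and the implicit function theorem, the continuous function $h$ is analytic on each gap. It is analytic near $E$ by (\ref{eq:h}). So $h\in\A$, and again we take $g=h$.
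\smallskip

{\em Step 3: every $D_J$ is a band.} Let $\Pi'$ be the set of $p\in\Pi$ for which $p(f,Y)$ is a nonzero element of $\A[Y]$. We claim that $p(f,g_a)$ is a nonzero germ for $p\in\Pi'$ and $a\in E$. Otherwise $p$ would vanish on the band $D_J$ of an adjacent gap. The coefficients of $p(f,Y)$ would then vanish on $J$, and hence everywhere.

For each $a\in E$, choose an integer $k_a\ge1$ greater than the orders of vanishing at $a$ of all the $p(f,g_a)$ with $p\in\Pi'$. Choose $u,q\in\A$ such that $u$ has a zero of order $k_a$ at each $a\in E$ and no other real zeros, and
$$ q\equiv g_a \pmod{(t-a)^{k_a}}\qquad\mbox{for all $a\in E$.} $$
If $E$ is finite, polynomials will do. Otherwise we obtain $u$ as a Weierstrass product, and $q$ as the real part of an entire function given by Mittag-Leffler interpolation. By (\ref{eq:h}), $w_0=(h-q)/u$ extends to a continuous function on $\R$. We will take $g=q+uw$, with $w\in\A$ close to $w_0$.

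Let $U$ be the set of $(b,c)\in\R^2$ such that either $b\in E$, or $b$ lies in a gap $J$ and
$$ \big(f(b),\ q(b)+u(b)c\big)\in D_J. $$
We claim that the graph of $w_0$ lies in the interior of $U$. Over a gap this is clear, since the bounding functions of a band are continuous.

Let $a\in E$, let $b\neq a$ be close to $a$, and let $c$ range over the interval $|c-w_0(b)|\le1$. Then $y=q(b)+u(b)c$ ranges over an interval containing $h(b)=g_a(b)$. Uniformly in $c$ we have $y=g_a(b)+O(|b-a|^{k_a})$, and therefore
$$ p(f(b),y)=p(f(b),g_a(b))+O(|b-a|^{k_a}). $$
By the choice of $k_a$, this is nonzero for all $p\in\Pi'$ once $b$ is close enough to $a$. For $p\in\Pi\setminus\Pi'$ the polynomial $p(f(b),Y)$ is identically zero. So the interval of values $y$ contains none of the roots $\xi_j(f(b))$. It therefore lies in a single band, which by (\ref{eq:h}) is the prescribed one. This proves the claim.

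Let $\varepsilon(b)$ be the smaller of $1$ and the distance from $(b,w_0(b))$ to the complement of $U$. Then $\varepsilon$ is positive and continuous. In case (N), both $w_0$ and $\varepsilon$ are semialgebraic. By the approximation theorems there is a $w\in\A$ with $|w-w_0|<\varepsilon$. Put $g=q+uw$.

The graph of $w$ lies in $U$, so $(f,g)$ maps each gap $J$ into $D_J$. This gives the right labels on the gaps, and the right cells $D^-$ and $D^+$ at each $a\in E$. Since $g(a)=g_a(a)$, the cell $D^0$ is right too. Finally, $g\equiv g_a$ modulo $(t-a)^{k_a}$. So $p(f,g)$ and $p(f,g_a)$ have the same leading term at $a$ if $p\in\Pi'$, and both are zero if $p\in\Pi\setminus\Pi'$. By Lemma~\ref{lemma:leading}, $(f,g)$ and $(f,g_a)$ satisfy the same formulas of $\Delta$ in $\A_a$. Thus $(f,g)$ has label $\ell(a)$ at $a$. \done

\section{Decidability}

\subsection{Eliminating quantifiers over functions}

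\begin{Theorem}[Elimination theorem]\label{theorem:elimination}
Given a global formula $\Phi(x)$, we can compute local formulas $\varphi_1(x),\ldots,\varphi_k(x)$ and a monadic formula $\Psi$ such that, for all $f\in\A^n$,
$$ \A\models\Phi(f)\quad\mbox{if and only if}\quad \M\models\Psi\big(\tv{\varphi_1(f)},\ldots,\tv{\varphi_k(f)}\big). $$
\end{Theorem}

\Pf The right side makes sense by Lemma~\ref{lemma:ordinary}(ii). We use induction on $\Phi$. For a $\Q$-semialgebraic set $S$, the condition $f(a)\in S$ is expressed in $\A_a$ by a local formula, using $P^0$. The corresponding pointwise condition says that the truth set of this formula is the whole line. For Boolean connectives, we merge the lists of local formulas and apply the same connective to the monadic formulas.

Now suppose that $\Phi(x,y)$ has been reduced to $\Psi$ and $\Delta=\{\varphi_1,\ldots,\varphi_k\}$. Form the cells and labels for $\Delta$. We describe an assignment of labels by the sets $Y_\lambda=\{a:\ell(a)=\lambda\}$, which are tame if the assignment is a plan. By Lemma~\ref{lemma:gluing}, $\A\models\exists y\,\Phi(f,y)$ if and only if there are tame sets $Y_\lambda$, one for each label, such that
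\begin{enumerate}
\item the $Y_\lambda$ partition $R$, and the assignment they describe satisfies condition (a) of Definition~\ref{definition:plan};
\item $Y_\lambda\subseteq\tv{\exists y\,\lambda(f,y)}$ for every $\lambda$;
\item $\Psi(X_1,\ldots,X_k)$ holds, where $X_i$ is the union of the $Y_\lambda$ for which $\varphi_i$ belongs to the last component of $\lambda$.
\end{enumerate}
There are finitely many labels, and ``sparse'' and ``gap'' are expressible in $\M$. So this is a monadic statement about the truth sets of the local formulas $\exists y\,\lambda(x,y)$. Every step in forming it is effective. \done

\subsection{Functions on the line}

\begin{Theorem}\label{theorem:line}
In each of the cases (C), (N), and (O), there is an algorithm that decides, given a global formula $\Phi(x)$ in one free variable, whether $\A\models\Phi(t)$. In particular, the first-order theory of the ring $\A$ with a constant symbol for $t$ is decidable.
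\end{Theorem}

\Pf Apply Theorem~\ref{theorem:elimination}, compute the sets $\tv{\varphi_i(t)}$ by Lemma~\ref{lemma:ordinary}(iii), and decide whether they satisfy $\Psi$ by Lemma~\ref{lemma:monadic}(ii). \done

\begin{Corollary}[Hilbert's tenth problem]
One can decide whether a finite system of polynomial equations with coefficients in $\Z[t]$ has a solution in real analytic functions on $\R$. Moreover, the following have decidable first-order theories with a symbol for $t$: the field of real meromorphic functions on $\R$, the ring of germs of holomorphic functions along $\R\subseteq\C$, and the fraction field of that ring.
\end{Corollary}

\Pf The first assertion is a special case of the theorem. With $\A$ as in case (O), the three structures are the fraction field of $\A$, the ring $\A[\sqrt{-1}]$, and its fraction field. Each is interpretable in $\A$. \done

\subsection{Functions on curves}

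\begin{Theorem}\label{theorem:curves}
Let $X$ be a nonempty set of dimension at most one, definable in an o-minimal expansion of a real closed field $R$. Then the ring of continuous definable functions from $X$ to $R$ has a decidable first-order theory.
\end{Theorem}

\Rem A pointwise condition cannot compare values at two different points. We therefore lay the edges of $X$ over the line so that each vertex has just one position.
\medskip

\Pf By the triangulation theorem \cite[Chapter 8]{vdd}, we may assume that $X$ is a union of vertices and open edges of a finite simplicial complex. Number the vertices that belong to $X$ as $1,\ldots,k$. For each open edge $e\subseteq X$, let $I_e=[i,j]$ if its endpoints $i<j$ both belong to $X$. Let $I_e=[i,\infty)$ if only the endpoint $i$ belongs to $X$, and $I_e=R$ if neither does. There is a definable homeomorphism from $I_e$ onto the closure of $e$ in $X$ that takes each endpoint $i$ of $I_e$ to the vertex $i$.

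Let $\A$ be as in case (C). Every continuous definable function on $I_e$ extends to a member of $\A$. So the continuous definable functions on $X$ are represented by the tuples $((f_i)_{i\le k},(f_e)_e)$ from $\A$ such that $f_e(i)=f_i(i)$ whenever $i$ is an endpoint of $I_e$. Two tuples represent the same function when their $f_i$ agree at $i$ and their $f_e$ agree on $I_e$. The ring operations are computed componentwise.

These are all pointwise conditions on the tuples together with $t$. Hence every sentence about the ring of $X$ translates effectively into a statement $\Phi(t)$, and Theorem~\ref{theorem:line} applies. \done

Together with \cite{dt}, this gives a dichotomy. For a connected semialgebraic set $X\subseteq\R^N$ of pure dimension $d$, the ring of continuous semialgebraic functions on $X$ is decidable if and only if $d\le1$.

\subsection{A transfer principle}

\begin{Theorem}\label{theorem:transfer}
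Let $R\subseteq R'$ be real closed fields. Let $\A$ be the ring of continuous semialgebraic functions on $R$, and $\A'$ the ring of continuous functions on $R'$ definable in some o-minimal expansion of $R'$. Then the natural embedding of $\A$ in $\A'$ is elementary.
\end{Theorem}

\Pf Let $f\in\A^n$, let $f'$ be its extension to $R'$, and let $\Phi(x)$ be a global formula. Theorem~\ref{theorem:elimination} gives the same $\varphi_i$ and $\Psi$ for both rings. Let $\Pi$ contain the polynomials that Lemma~\ref{lemma:leading} gives for the $\varphi_i$. Choose a finite set $E\subseteq R$ such that on each gap all the $p(f)$, for $p\in\Pi$, have constant sign, and $f$ stays inside or outside each $S_{\varphi_i}$. By Tarski's theorem, $f'$ behaves in the same way on the corresponding gap in $R'$. By Lemma~\ref{lemma:ordinary}(i), the truth values of the $\varphi_i$ on corresponding gaps agree.

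At a point $a\in E$, each nonzero germ $p(f_\pm)$ is semialgebraic, so it is asymptotic to $cs^q$ for some nonzero $c\in R$ and some $q\in\Q$. By Tarski's theorem the same holds for $p(f'_\pm)$. In both valued fields the angular component is therefore $c$, and the value is $q\,v(s)$. By Lemma~\ref{lemma:leading}, the truth values of the $\varphi_i$ at $a$ agree as well.

So the two tuples of truth sets have the same finite pattern. By Lemma~\ref{lemma:monadic}(i), $\A\models\Phi(f)$ if and only if $\A'\models\Phi(f')$. \done

\section{Consequences and limitations}

\subsection{A decidable Kripke model whose points are functions}
We return to the kind of model with which we began. Let $\mathcal K$ be the Kripke model whose root is the ring $\A$ of continuous semialgebraic functions on $\R$, with one leaf for each $a\in\R$. That leaf is the ordered field $\R$, and the map to it is evaluation at $a$. An equation, or an assertion of positivity, is forced at the root when it holds at every leaf.

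\begin{Corollary}
One can decide whether a sentence in the language of ordered rings is forced at the root of $\mathcal K$.
\end{Corollary}

\Pf We define by induction a global formula $\phi^*$ saying that the root forces $\phi$. The statement that $\phi$ holds at all leaves is a pointwise condition, which we call $\phi^L$. For atomic $\phi$, let $\phi^*=\phi^L$. The translation commutes with $\land$, $\lor$, and $\exists$. Negation is implication of $0=1$, and the remaining clauses are
$$ (\phi\to\psi)^*=(\phi^*\to\psi^*)\land(\phi\to\psi)^L,\qquad
(\forall x\,\phi)^*=(\forall x\,\phi^*)\land(\forall x\,\phi)^L. $$
Now apply Theorem~\ref{theorem:line}. \done

For example, $\mathcal K$ forces that nonzero elements have reciprocals and that nonnegative elements have square roots. It does not force $\forall x\,(0<x\lor x<1)$, as we see by taking $x=t$. Nor does it force that every cubic has a root, by the second example in \S\ref{section:why}. We make no decidability claim for Beeson's own models. They are generated by square roots and quotients, whereas Lemma~\ref{lemma:gluing} needs real roots of polynomials of every degree.

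\subsection{Can the decision method be improved?}

\begin{Theorem}\label{theorem:limits}
In each of the three cases:

(i) The ring $\A$, with $t$ and a predicate for the constant functions, is undecidable. Hence the constants are not definable from $t$.

(ii) No decision method for the ring $\A$ runs in time bounded by a tower of exponentials of fixed height.
\end{Theorem}

\Rem The argument for (i) is essentially R.~Robinson's \cite{robinson}. It applies to entire functions because there the constants are definable, by Picard's theorem.
\medskip

\Pf In this proof $f$ is a single function, and $Z(f)$ is its zero set. A member of $\A$ is a unit exactly when it has no zero. Hence $Z(f)\subseteq Z(g)$ if and only if $f^2+(1-hg)^2$ is a unit for every $h$. (If $f(a)=0\neq g(a)$, take $h=1/g(a)$.) So in the language of rings we can speak of zero sets, and of points, which are the minimal nonempty zero sets.

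We can express the sign of $g$ at a point $a$, since $g(a)\ge0$ if and only if some $g-h^2$ vanishes at $a$. A point $c$ is strictly between $a$ and $b$ if and only if some function with zero set $\{c\}$ is positive at $a$ and negative at $b$. Finally, the finite sets are the zero sets that contain no interval and lie between two points.

Ad (i): A constant $d$ determines the point $Z(t-d)$. A constant $c$ is a natural number if and only if there is a finite set that contains $0$, and that contains $d+1$ whenever it contains a constant $d\neq c$. So arithmetic is definable.

Ad (ii): A finite binary word can be represented by two distinct points $a,b$ and two finite sets $E_1\subseteq E$ between them. The positions are the points of $E$, read from $a$ to $b$, and $E_1$ marks the ones. This reduces, in polynomial time, the satisfiability of first-order sentences in finite ordered words to the theory of $\A$. That problem has no algorithm with such a time bound, by Stockmeyer \cite{stockmeyer}. \done

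\section{Conclusion}
Our results can be summarized as follows.
\begin{itemize}
\item The ring of continuous semialgebraic functions on a curve is decidable. The undecidability found by Darni\`ere and Tressl begins exactly in dimension two.
\item The rings of Nash functions and of real analytic functions on the line are decidable, although the ring of entire functions is not.
\item The reason is the same in all three cases. A function with prescribed local behavior exists as soon as suitable germs exist at each point and their cells match from left to right. Quantifiers over functions can therefore be replaced by quantifiers over labelings of the line.
\end{itemize}

\end{document}
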